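\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\bF{\mathbb{F}}
\newcommand\bD{\mathbb{D}}
\newcommand\bP{\mathbb{P}}
\newcommand\C{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cL{\mathcal{L}}
\newcommand\cM{\mathcal{M}}
\newcommand\cO{\mathcal{O}}
\newcommand\m{\mathfrak{m}}
\newcommand\fd{\mathfrak{d}}
\newcommand\fl{\mathrm{fl}}
\newcommand\ten{\otimes}
\newcommand\by{\times}
\newcommand\Def{\mathrm{Def}}
\newcommand\Hom{\mathrm{Hom}}
\newcommand\End{\mathrm{End}}
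\newcommand\Lie{\mathrm{Lie}}
\newcommand\Aff{\mathrm{Aff}}
\newcommand\GL{\mathrm{GL}}
\newcommand\Spec{\mathrm{Spec}\,}
\newcommand\Spf{\mathrm{Spf}\,}

\begin{document}

\begin{abstract}
We determine, up to finite extension of scalars, the singularities of the closure of the characteristic zero locus in the moduli stack of finite flat group schemes. They are precisely the flat singularities whose generic fibre has stably free cotangent module. On the whole stack, every singularity of characteristic $p$ occurs, and every singularity on which $p$ is nilpotent occurs up to retraction and extension of scalars. The main tool is a local model for truncated Barsotti--Tate groups with an action of a wildly ramified, non-maximal order.
\end{abstract}

\title{Singularities of the moduli stack of finite group schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

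In \cite{Pri} \S 6.4, Pridham constructed a derived moduli stack of finite group schemes, and described its tangent and obstruction groups. This leaves open the question of which equations the obstructions actually impose, or in other words how singular the underlying stack $\cM$ of finite locally free group schemes can be.

The classical examples are all mild. Group schemes of order $p$ are governed by the equation $xy=p$ (\cite{TO}), Raynaud's group schemes by products of such equations (\cite{Ray}), and truncated Barsotti--Tate groups have smooth moduli (\cite{Ill}). Commutative finite group schemes lift to characteristic $0$, although non-commutative ones need not (\cite{OM}). On the other hand, many moduli spaces have every singularity of finite type over $\Z$; this is Vakil's Murphy's law (\cite{Vak}), which Jelisiejew proved for Hilbert schemes of points up to retraction (\cite{Jel}). No such statement can hold for $\cM$, because Cartier's theorem makes $\cM$ \'etale in characteristic $0$. For the same reason, the usual constructions from configurations of points and lines are unavailable in mixed characteristic.

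In this paper, we find the statement which replaces Murphy's law. Let $\cM^{\fl}\subset\cM$ be the schematic closure of the characteristic $0$ locus. It is the moduli stack of integral models of finite groups, or dually of Hopf orders in group algebras, whose classification has been pursued group by group (see \cite{Chi} and \cite{MRT}). Any singularity $R$ of $\cM^{\fl}$ in residue characteristic $p$ is flat, and the module of differentials $\Omega_R[1/p]$ is stably free. Our main result, Theorem \ref{main}, is the converse: \emph{every flat singularity with $\Omega_R[1/p]$ stably free occurs on $\cM^{\fl}$, after extending scalars to any $p$-adic field whose different is sufficiently divisible by $p$}. This holds for all primes, up to smooth equivalence in the sense of \cite{Vak}, with no retraction.

Thus $\cM^{\fl}$ has, after adjoining enough $p$-power roots of unity, every flat complete intersection singularity with smooth generic fibre, and its normalisation is not Cohen--Macaulay. The criterion is finer than smoothness of the generic fibre. For instance, when $p$ is odd and $n\ge2$, the singularity
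\[
\{x_1^2+\ldots+x_n^2=p\}/\{\pm1\}
\]
occurs after some extension of scalars if and only if $n$ is $2$, $4$ or $8$ (Proposition \ref{hurwitz}).

We also treat points of $\cM$ which do not lift to characteristic $0$. Theorem \ref{charp} shows that every singularity of characteristic $p$ occurs on $\cM$, and Theorem \ref{nilp} that every singularity on which $p$ is nilpotent occurs up to retraction and extension of scalars. The group schemes we use have commutative identity components, as do all their deformations. For such group schemes and odd $p$, Corollary \ref{needram} shows that the extension of scalars in Theorem \ref{main} cannot be omitted. We do not know whether it can be avoided by using other group schemes.

Beware that $\cM^{\fl}$ is not one of the moduli spaces of finite flat models of \cite{Kis}, in which the base ring is fixed and the coefficients vary.

The paper is organised as follows. Section \ref{background} establishes the necessary condition (Proposition \ref{necessary}), and shows that a singularity satisfying it can be defined, modulo torsion, by bilinear equations which are generically transverse (Proposition \ref{present}). A form of the implicit function theorem of \cite{Tou} and \cite{Elk} then allows us to replace such equations $f=0$ with divisibility conditions $f=\lambda y$. The latter impose nothing in characteristic $0$, which is why they can be realised on $\cM$.

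In Section \ref{groups}, we pass from group schemes to modules. Proposition \ref{modtogp} shows that the deformations of a connected commutative group scheme with an action of a finite ring are, up to smooth parameters, those of a suitable non-commutative group scheme.

Section \ref{models} studies the module schemes $H_0[p^N]$, for $H_0$ a $p$-divisible group with an action of an order $\Lambda$. Adapting the local model diagrams of \cite{dJ} and \cite{RZ}, Theorem \ref{locmod} describes their deformation rings modulo torsion as dilatations of a Grassmannian.

For maximal orders, ramification is known to give singular local models (\cite{PR}), but the singularities of their flat closures are very restricted (see \cite{FHLR}). The key construction of this paper is in Section \ref{orders}, where $\Lambda$ is instead a triangular algebra over a ramified ring of integers. Proposition \ref{grass} shows that the resulting equations are $m(x,x')=\fd w$, where $m$ is an arbitrary bilinear map and $\fd$ is the different.

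Section \ref{results} combines these results to prove the theorems, and gives examples.

\tableofcontents

\section{Background on singularities}\label{background}

Fix a prime $p$, and set $k:=\bar{\bF}_p$ and $W:=W(k)$. The letters $K$ and $K_0$ will denote finite extensions of $W[1/p]$. We write $\cO_K$ for the ring of integers of $K$, and $\fd_K$ for a generator of the different of $\cO_K$ over $W$.

\subsection{Versal rings}

Let $\hat{\C}$ be the category of complete Noetherian local $W$-algebras with residue field $k$, and $\C$ the full subcategory of Artinian rings. A surjection $R'\to R$ in $\C$ is \emph{small} if its kernel is killed by $\m_{R'}$.

\begin{definition}
A \emph{singularity over $\cO_K$} is the completed local ring of an $\cO_K$-scheme of finite type at a $k$-point. Say that $R,R'\in\hat{\C}$ are \emph{equivalent} if $R[[t_1,\ldots,t_a]]\cong R'[[t_1,\ldots,t_b]]$ as $W$-algebras, for some $a,b$. Say that $R$ is a \emph{retract} of $R'$ if there are morphisms $R\to R'\to R$ in $\hat{\C}$ composing to the identity. Write $R^{\fl}$ for the quotient of $R$ by its $p$-power torsion, and say that $R$ is \emph{flat} if $R=R^{\fl}$.
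\end{definition}

A \emph{versal ring} for a deformation problem $\mathcal{X}$ on $\C$ is an object $R\in\hat{\C}$ with a formally smooth map $\Spf R\to\mathcal{X}$. All of our deformation problems will be pro-representable, or completions of algebraic stacks of finite type, so versal rings exist and are unique up to equivalence (\cite{Sch}). If $\mathcal{X}\to\mathcal{Y}$ is formally smooth, then a versal ring for $\mathcal{X}$ is also one for $\mathcal{Y}$.

\begin{definition}
Let $\cM$ be the stack over $W$ of finite locally free group schemes, so $\cM=\coprod_r[Y_r/\GL_r]$, for $Y_r$ the affine scheme of commutative Hopf algebra structures on $W^r$. Let $\cM^{\fl}$ be the schematic closure of its generic fibre.

Given a finite group scheme $G_0$ over $k$, write $\Def(G_0)$ for its deformation groupoid, and $R_{G_0}$ for a versal ring. Say that $R\in\hat{\C}$ \emph{occurs on $\cM$} (resp. \emph{on $\cM^{\fl}$}) if it is equivalent to $R_{G_0}$ (resp. to $R_{G_0}^{\fl}$) for some $G_0$.
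\end{definition}

\begin{definition}
For $R\in\hat{\C}$, let $\Omega_R$ be the module of continuous differentials over $W$. Say that $R$ is \emph{stably parallelisable} if $\Omega_R[1/p]$ is a stably free $R[1/p]$-module.
\end{definition}

This property depends only on $R^{\fl}$. It is invariant under equivalence, since $\Omega_{R[[t]]}=(\Omega_R\oplus R\,dt)\ten_RR[[t]]$, and we may restrict to $t=0$. For a singularity, it implies that the generic fibre is smooth.

\begin{proposition}\label{necessary}
If $R$ occurs on $\cM$ or on $\cM^{\fl}$, then $R$ is stably parallelisable.
\end{proposition}
\begin{proof}
By Cartier's theorem, finite locally free group schemes over $\Q$-algebras are \'etale, so they and their isomorphisms lift uniquely along nilpotent extensions. Thus the generic fibre of $\cM$ is \'etale over $W[1/p]$. The generic fibre of $Y_r$ is a $\GL_r$-torsor over it, so has free cotangent sheaf, and we may take $R_{G_0}$ to be a completed local ring of $Y_r$.
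\end{proof}

\subsection{Transverse sequences}

\begin{definition}
Let $S=\cO_K[[t_1,\ldots,t_n]]$, and take a sequence $f=(f_1,\ldots,f_c)$ in $\m_S$, regarded as a column vector, with Jacobian matrix $J$. Say that $f$ is \emph{transverse} if $J$ has rank $c$ at every point of $\Spec (S/(f))[1/p]$. Equivalently, there are a non-zero $\delta\in\cO_K$ and an $n\by c$ matrix $\Psi$ over $S$ with
\begin{equation}\label{delta}
J\Psi\equiv\delta\cdot 1_c \mod (f).
\end{equation}
Say that $R\in\hat{\C}$ is transverse if it is the quotient of some $W[[t_1,\ldots,t_n]]$ by a transverse sequence.
\end{definition}

\begin{lemma}\label{indep}
If $R$ is transverse, then the kernel $I$ of any surjection $W[[t_1,\ldots,t_n]]\to R$ is generated by a transverse sequence.
\end{lemma}
\begin{proof}
If $R[1/p]=0$, any generating sequence will do, so assume otherwise. Let $\nu$ be the minimal number of generators of $I$, and recall that $n-\nu$ depends only on $R$. For any generating sequence of length $c$, the dimension of the fibre of $\Omega_R$ at a point is $n-\mathrm{rk}\,J\ge n-\nu\ge n-c$. Thus a transverse generating sequence exists if and only if all fibres of $\Omega_R[1/p]$ have dimension $n-\nu$, and this condition is independent of the presentation.
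\end{proof}

The following is a variant of Tougeron's implicit function theorem.

\begin{lemma}\label{tougeron}
Take $f$ and $\delta$ satisfying (\ref{delta}), and $\lambda\in\delta^2\cO_K$. Then there is an $\cO_K$-algebra isomorphism
\[
S[[y_1,\ldots,y_c]]/(f-\lambda y)\cong (S/(f))[[y_1,\ldots,y_c]],
\]
compatible with the maps to $S/(f)$ given by $y\mapsto0$.
\end{lemma}
\begin{proof}
Taylor's formula and (\ref{delta}) give
\[
f(t+(\lambda/\delta)\Psi y)=(1+\Theta)f+\lambda y+(\lambda/\delta)^2Q,
\]
for a matrix $\Theta$ with entries in $(y)$, and a vector $Q$ with entries in $(y)^2$. The substitution
\[
t\mapsto t+(\lambda/\delta)\Psi y,\qquad y\mapsto y+(\lambda/\delta^2)Q
\]
is an automorphism of $S[[y]]$, since it is unipotent on the cotangent space. It is the identity modulo $(y)$, and sends $f-\lambda y$ to $(1+\Theta)f$.
\end{proof}

\subsection{Bilinear equations}

\begin{definition}\label{bildef}
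Let $\cO$ be either $\cO_K$ or $k$, and let $v_0,\ldots,v_n$ be the standard basis of $\cO^{n+1}$. A \emph{bilinear system} over $\cO$ is a bilinear map $m:\cO^{n+1}\by\cO^{n+1}\to\cO^c$ for which $m(v_0,v_0)$ vanishes in $k^c$. Set
\[
Z_m:=\cO[[x-v_0,x'-v_0]]/(m(x,x')),
\]
where $x=(x_0,\ldots,x_n)$ and $x'=(x_0',\ldots,x_n')$. When $\cO=\cO_K$, say that $m$ is transverse if the sequence $m(x,x')$ is so.
\end{definition}

\begin{lemma}\label{bilinear}
Take polynomials $f_1,\ldots,f_c\in\cO[t_1,\ldots,t_n]$ with constant terms in $\m_{\cO}$. Then there is a bilinear system $m$ over $\cO$ with $Z_m\cong(\cO[[t]]/(f))[[z_1,z_2]]$, which is transverse if $f$ is so.
\end{lemma}
\begin{proof}
By repeatedly adding a variable $t'$ and an equation $t'=t_it_j$, we may assume that the $f_j$ have degree at most $2$. Choose bilinear forms $\tilde f_j$ with $\tilde f_j((1,t),(1,t))=f_j(t)$, and let $m$ consist of these together with the forms $x_ix_0'-x_0x_i'$ for $1\le i\le n$. The isomorphism is given by $x=(1+z_1)(1,t)$ and $x'=(1+z_2)(1,t)$. We have increased by $2$ both the fibre dimensions of $\Omega$ and the excess of variables over equations, so transversality is preserved.
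\end{proof}

\begin{proposition}\label{present}
If $R$ is a flat, stably parallelisable singularity over $\cO=\cO_{K_0}$, then there is a transverse bilinear system $m$ over $\cO$ with $Z_m^{\fl}\cong R[[z_1,z_2]]$ as $\cO$-algebras.
\end{proposition}
\begin{proof}
Write $R$ as the completion of a finitely generated flat $\cO$-algebra $A$ at a $k$-point. For suitable $a,b$, the functor sending an $A$-algebra $C$ to the set of isomorphisms $(\Omega_{A/\cO}\oplus A^a)\ten_AC[1/p]\cong C[1/p]^b$ has a point over $R$. It preserves filtered colimits, so by Artin approximation (\cite{Art} Theorem 1.12) it has a point over an \'etale neighbourhood. We may therefore assume that $\Omega_{A/\cO}[1/p]$ is stably free, and in particular that $A[1/p]$ is smooth.

Write $A=\cO[t]/I$, with our point at $t=0$. The conormal sequence shows that $(I/I^2)[1/p]$ is stably free. After adding variables which map to $0$ in $A$, it becomes free, with a basis $f_1,\ldots,f_c\in I$.

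We now use the idempotent trick of \cite{MK}. By Nakayama's lemma, there are $g\in I$ and $h\ge0$ for which $(1-g/p^h)I\subset(f)$ in $\cO[t][1/p]$. Introduce a further variable $z$. In $\cO[[t,z]][1/p]$ the element $1-z$ is a unit, so we have an equality of ideals
\[
(f_1,\ldots,f_c,\ g-p^hz)=(I,z).
\]
As $A[1/p]$ is smooth of codimension $c+1$ in $\cO[t,z][1/p]$, the sequence on the left is transverse. The ring $\cO[[t,z]]/(f,g-p^hz)$ surjects onto the flat ring $R$, with $p$-power torsion kernel. Now apply Lemma \ref{bilinear}.
\end{proof}

\section{Group schemes from module schemes}\label{groups}

Throughout this section, $q\ge3$ is a power of $p$, and $B$ is a non-zero associative $W(\bF_q)$-algebra of finite cardinality. A \emph{$B$-module scheme} is a finite locally free commutative group scheme $A$ with a ring homomorphism $B\to\End(A)$. Fix a connected $B$-module scheme $A_0$ over $k$, and write $\Def_B(A_0)$ for its deformation groupoid.

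\begin{definition}\label{gammadef}
Let $\Gamma\subset\GL_4(B)$ be the subgroup generated by the elementary matrices $e_{ij}(b)$, for $i\ne j$ and $b\in B$, together with the group $T\cong(\bF_q^{\by})^4$ of diagonal matrices with Teichm\"uller entries. Set
\[
G(A_0):=A_0^4\rtimes\Gamma.
\]
\end{definition}

Any deformation $G$ of $G(A_0)$ over $R\in\C$ is an extension of the constant group $\Gamma$ by its identity component $G^0$, which is a deformation of $A_0^4$.

\begin{lemma}\label{comm}
For any such deformation, $G^0$ is commutative.
\end{lemma}
\begin{proof}
By induction on the length of $R$, we may assume that $G^0$ is commutative modulo the kernel $J$ of a small surjection. For a flat $R$-algebra $C$, the kernel of $G^0(C)\to G^0(C/JC)$ is $\Lie(A_0^4)\ten_kJ\ten_k(C/\m_RC)$, and the action of $G$ on it by conjugation factors through $\Gamma$. The commutator is therefore given by a morphism of $k$-schemes
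\[
\kappa:A_0^4\by A_0^4\to(\Lie(A_0)\ten_kJ)^4.
\]
The usual commutator identities show that $\kappa$ is biadditive and $\Gamma$-equivariant.

Write $x^i$ for a point $x$ of $A_0$ placed in the $i$th factor. For distinct $i,j,l$, we have
\[
\kappa(x^i,y^j)=(e_{il}(1)-1)\kappa(x^l,y^j),
\]
which lies in the $i$th factor. By symmetry it also lies in the $j$th, so vanishes. Then $\kappa(x^i,y^i)=(e_{il}(1)-1)\kappa(x^i,y^l)=0$ as well.
\end{proof}

It follows that $\Gamma$ acts on $G^0$ by conjugation.

\begin{lemma}\label{steinberg}
The functor $A\mapsto A^4$ is an equivalence from $\Def_B(A_0)$ to the groupoid of deformations of $A_0^4$ as a commutative group scheme with $\Gamma$-action.
\end{lemma}
\begin{proof}
We construct the inverse. Take such a deformation $X$. The ring $\Z_p[T]$ is a product of discrete valuation rings, and the four diagonal entries define distinct factors, since they have distinct kernels. This gives a decomposition $X=\bigoplus_{i=1}^4X_i$, with each $X_i$ a deformation of $A_0$. As $e_{ij}(b)$ commutes with the subgroup $\{t_i=t_j\}$ of $T$, the same argument shows that it preserves $X_i\oplus X_j$, and $X_l$ for each $l\ne i,j$.

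For fixed $l$, the matrices $e_{ij}(b)$ with $i,j\ne l$ generate a perfect group. It acts on $X_l$ by automorphisms which are trivial over $k$. Such automorphisms form a nilpotent group, so the action is trivial.

Write $\beta_{ij}(b):X_j\to X_i$ for the $(i,j)$ component of $e_{ij}(b)$, noting that $\beta_{ij}(1)$ is an isomorphism. Take $l\ne i,j$. The matrix $e_{ij}(b)$ commutes with $e_{il}(1)$, and evaluating both composites on $X_l$ shows that $e_{ij}(b)$ is the identity on $\beta_{il}(1)X_l=X_i$. It also commutes with $e_{lj}(1)$, and comparing $(l,j)$ components shows that its $(j,j)$ component is the identity. Hence $e_{ij}(b)=1+\beta_{ij}(b)$.

The Steinberg relations now say that $\beta_{ij}$ is additive, and that $\beta_{ij}(b)\beta_{jl}(b')=\beta_{il}(bb')$ for distinct $i,j,l$. The isomorphisms $\beta_{ij}(1)$ thus identify all the $X_i$ with a single group scheme $A$, and all the $\beta_{ij}$ with a single ring homomorphism $\beta:B\to\End(A)$. Finally, $t=\mathrm{diag}(\zeta,1,1,1)$ acts trivially on $X_j$ for $j\ne1$, and the relation $te_{12}(1)t^{-1}=e_{12}(\zeta)$ shows that it acts on $X_1$ as $\beta(\zeta)$. The same holds for the other entries, so $X=A^4$ with its standard action.
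\end{proof}

\begin{proposition}\label{modtogp}
The morphism $\Def(G(A_0))\to\Def_B(A_0)$ given by Lemmas \ref{comm} and \ref{steinberg} is formally smooth.
\end{proposition}
\begin{proof}
Given a $B$-module scheme $A$ and an $A^4$-torsor $P$, let $\Aff(P)$ be the sheaf of pairs $(\gamma,\phi)$, where $\gamma\in\Gamma$ and $\phi$ is an automorphism of $P$ with $\phi(a\cdot x)=\gamma(a)\cdot\phi(x)$. This is an extension of $\Gamma$ by $A^4$, so is a finite locally free group scheme.

Take a deformation $G$ over $R$, with $G^0=A^4$. Choose a scalar matrix $\zeta\ne1$ in $T$, and let $P\subset G$ be the fibre over $\zeta$. Since $\zeta$ is central, $G$ acts on $P$ by conjugation. Since $1-\zeta$ is a unit in $B$, this action makes $P$ into an $A^4$-torsor. The resulting map $G\to\Aff(P)$ is a morphism of extensions, hence an isomorphism.

Now suppose that $A'$ lifts $A$ along a small surjection $R'\to R$. The classifying stack of $(A')^4$ is smooth, so $P$ lifts to an $(A')^4$-torsor $P'$, and $\Aff(P')$ is the required lift of $G$.
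\end{proof}

\section{Module schemes from orders}\label{models}

Write $\bD(H)$ for the contravariant Dieudonn\'e crystal of a $p$-divisible group $H$. We will use two standard results for a small surjection $R'\to R$, whose kernel we equip with the trivial divided powers. Both are valid for all $p$.
\begin{enumerate}
\item (Grothendieck--Messing, \cite{Mes} V.1.6.) The category of $p$-divisible groups over $R'$ is equivalent to that of $p$-divisible groups $H$ over $R$ with a lift of the Hodge filtration to a direct summand of $\bD(H)(R')$.
\item (Grothendieck, \cite{Ill} Th\'eor\`eme 4.4.) Given $H$ over $R$, every truncated Barsotti--Tate group of level $N$ over $R'$ lifting $H[p^N]$ is isomorphic, as a lift, to $H'[p^N]$ for some lift $H'$ of $H$.
\end{enumerate}
Recall also that a homomorphism of $p$-divisible groups over $R\in\C$ is determined by its restriction to $k$.

Fix an associative $\Z_p$-algebra $\Lambda$, free of finite rank, and a $p$-divisible group $H_0$ over $k$ with a left $\Lambda$-action. Then $M:=\bD(H_0)(W)$ is a right $\Lambda\ten W$-module, and \emph{we assume that it is projective}. Unadorned tensor products in this section are over $\Z_p$, and $M_R:=M\ten_WR$.

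\begin{definition}\label{SI}
Let $F_0\subset M_k$ be the Hodge filtration. Let $S$ be the power series ring over $W$ which pro-represents direct summands $F\subset M_R$ lifting $F_0$, and let $I\subset S$ be the ideal defining the locus where $F$ is stable under $\Lambda$.
\end{definition}

\begin{theorem}\label{locmod}
Take $N\ge2$, and generators $f=(f_1,\ldots,f_c)$ for $I$. Then there is a versal ring $L$ for $\Def_{\Lambda/p^N}(H_0[p^N])$, with $S$-algebra homomorphisms
\[
S[[y_1,\ldots,y_c]]/(f-p^Ny)\to L\to S/I.
\]
The first is an isomorphism modulo $p$-power torsion, and the composition sends $y$ to $0$.
\end{theorem}

The proof occupies the next three subsections. The idea is to replace the finite group scheme with an isogeny, to which Grothendieck--Messing theory applies.

\subsection{Resolutions}

For any $p$-divisible group $H$, set $H^{\Lambda}:=\Hom_{\Z_p}(\Lambda,H)$, with left action $(\lambda\phi)(\lambda')=\phi(\lambda'\lambda)$. Thus $\bD(H^{\Lambda})=\bD(H)\ten\Lambda$. The action of $\Lambda$ on $H_0$ gives a $\Lambda$-linear embedding $H_0[p^N]\to H_0^{\Lambda}$, sending $x$ to $(\lambda\mapsto\lambda x)$. Let $H^1_0$ be the quotient. We then have $\Lambda$-linear isogenies
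\[
\alpha:H_0^{\Lambda}\to H_0^1,\qquad\beta:H_0^1\to H_0^{\Lambda},
\]
with both composites equal to $p^N$.

\begin{definition}
For $R\in\C$, let $\cD(R)$ be the set of isomorphism classes of pairs $(H,H^1)$ of deformations of the $p$-divisible groups $H_0,H_0^1$, such that the $\Lambda$-action on $H_0^1$ lifts to $H^1$, and $\alpha,\beta$ lift to maps between $H^{\Lambda}$ and $H^1$.
\end{definition}

Note that we do not ask for $\Lambda$ to act on $H$. The functor $\cD$ is pro-representable.

\begin{lemma}\label{Dsmooth}
The map $\cD\to\Def_{\Lambda/p^N}(H_0[p^N])$ given by $(H,H^1)\mapsto\ker\alpha$ is formally smooth.
\end{lemma}
\begin{proof}
Take $(H,H^1)\in\cD(R)$. The group $A:=\ker\alpha$ is finite locally free, and killed by $\beta\alpha=p^N$. Evaluation at $1\in\Lambda$ gives a map $A\to H[p^N]$, which is an isomorphism because it is so over $k$.

Let $A'$ be a $\Lambda/p^N$-module scheme lifting $A$ along a small surjection. The maps $p^i:A'\to A'[p^{N-i}]$ are faithfully flat over $k$, hence faithfully flat by the fibrewise criterion. Thus $A'$ is a truncated Barsotti--Tate group of level $N$, and $A'\cong H'[p^N]$ for some lift $H'$ of $H$. The inclusion $A'\to H'$ is adjoint to a $\Lambda$-linear embedding $A'\to(H')^{\Lambda}$, and $(H',(H')^{\Lambda}/A')$ is the required lift.
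\end{proof}

\subsection{Chains}

Let $\mu:M\ten\Lambda\to M$ be the action map, with kernel $Q$. Since $M$ is projective, $\mu$ has a $\Lambda\ten W$-linear section $\sigma$, and $Q$ is projective. The Dieudonn\'e module of $H_0^1$ is
\[
M^1:=\mu^{-1}(p^NM)=p^N\sigma(M)\oplus Q.
\]
The map $a:M^1\to M\ten\Lambda$ induced by $\alpha$ is the inclusion, and the map $b:M\ten\Lambda\to M^1$ induced by $\beta$ is multiplication by $p^N$.

\begin{definition}
A \emph{chain} over $R\in\C$ consists of a finite free $R$-module $D$, a right $\Lambda\ten R$-module $D^1$ which is finite free over $R$, and $\Lambda\ten R$-linear maps $a:D^1\to D\ten\Lambda$ and $b:D\ten\Lambda\to D^1$ with both composites equal to $p^N$.

A \emph{framing} consists of an $R$-linear isomorphism $g:M_R\to D$ and a $\Lambda\ten R$-linear isomorphism $g^1:M^1_R\to D^1$, such that $g\ten1$ and $g^1$ commute with $a$ and $b$.
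\end{definition}

\begin{lemma}\label{framing}
Given a small surjection $R'\to R$ and a chain $(D,D^1)$ over $R'$, every framing $(g,g^1)$ of its reduction to $R$ lifts to $R'$.
\end{lemma}
\begin{proof}
Lift the restriction of $g^1$ to the projective module $Q_R$ to a $\Lambda\ten R'$-linear map $\iota:Q_{R'}\to D^1$. The map $a\iota:Q_{R'}\to D\ten\Lambda$ is injective modulo $\m_{R'}$, so is injective with flat cokernel. Over $R$, the framing identifies this cokernel with $M_R$, and the identification lifts because $M$ is projective. We thus have an exact sequence of $\Lambda\ten R'$-modules
\[
0\to Q_{R'}\xrightarrow{a\iota}D\ten\Lambda\xrightarrow{\mathrm{pr}}M_{R'}\to0.
\]
The restriction of $\mathrm{pr}$ to $D\ten1$ lifts $g^{-1}$; let $\tilde g$ be its inverse. Then $\mathrm{pr}\circ(\tilde g\ten1)=\mu$, so $\tilde g\ten1$ maps $Q_{R'}$ onto the image of $a\iota$. After composing $\iota$ with an automorphism lifting the identity, we may assume that $a\iota=\tilde g\ten1$ on $Q_{R'}$.

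Now $M^1=b\sigma(M)\oplus Q$, with $b\sigma$ an isomorphism onto the first summand. Define $\tilde g^1$ to be $\iota$ on $Q_{R'}$, and by $\tilde g^1b\sigma=b(\tilde g\ten1)\sigma$ on the first summand. This lifts $g^1$, so is an isomorphism. Compatibility with $a$ and $b$ follows on each summand from $ab=ba=p^N$.
\end{proof}

\begin{definition}
Let $\cL(R)$ be the set of pairs of direct summands $F\subset M_R$ and $F^1\subset M^1_R$, lifting the Hodge filtrations of $H_0$ and $H_0^1$, such that
\begin{enumerate}
\item[(i)] $a(F^1)\subset F\ten\Lambda$ and $b(F\ten\Lambda)\subset F^1$;
\item[(ii)] $F^1$ is stable under $\Lambda$.
\end{enumerate}
Let $L$ be the $S$-algebra pro-representing $\cL$.
\end{definition}

\begin{lemma}\label{Lversal}
The ring $L$ is equivalent to any versal ring for $\Def_{\Lambda/p^N}(H_0[p^N])$.
\end{lemma}
\begin{proof}
Let $\tilde{\cD}(R)$ consist of the points $(H,H^1)\in\cD(R)$ together with a framing of the chain $(\bD(H)(R),\bD(H^1)(R))$ lifting the identity over $k$. This is pro-representable, and $\tilde{\cD}\to\cD$ is formally smooth by Lemma \ref{framing}. Transporting the Hodge filtrations gives a map $\tilde{\cD}\to\cL$, and by Lemma \ref{Dsmooth} it suffices to show that this is formally smooth.

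Take a small surjection $R'\to R$, a point of $\tilde{\cD}(R)$, and a lift of its image to $\cL(R')$. Evaluating the crystals on $R'$ gives a chain, and we lift the framing to it by Lemma \ref{framing}. The point of $\cL(R')$ then gives lifts of the Hodge filtrations, and hence lifts of $H$ and $H^1$. Conditions (i) and (ii) say precisely that $\alpha$, $\beta$ and the $\Lambda$-action lift too.
\end{proof}

From now on, we also call a ring versal if it is equivalent to a versal ring. All our statements are insensitive to this distinction.

\subsection{Equations}

\begin{proof}[Proof of Theorem \ref{locmod}]
Choose a $\Z_p$-basis $\lambda_0=1,\lambda_1,\ldots,\lambda_r$ for $\Lambda$, and identify $M\ten\Lambda$ with $M\oplus M^r$ by
\[
\sum_{i=0}^rm_i\ten\lambda_i\mapsto\Big(\sum_{i=0}^rm_i\lambda_i;\ m_1,\ldots,m_r\Big).
\]
Then $M^1=p^NM\oplus M^r$, which we identify with $M\oplus M^r$ on dividing the first coordinate by $p^N$. Thus $a=(p^N;1)$ and $b=(1;p^N)$. These are isomorphisms of Dieudonn\'e modules, so the Hodge filtration of $H^1_0$ becomes $F_0\oplus F_0^r$.

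Given $F\subset M_R$ lifting $F_0$, let $g_i:F\to M_R/F$ be the map induced by $\lambda_i$. In the universal case, the matrix entries of $g=(g_1,\ldots,g_r)$ generate $I$. We have
\[
F\ten\Lambda=\Big\{(m;\xi_1,\ldots,\xi_r)\,:\,\xi_i\in F,\ m\equiv\sum_ig_i(\xi_i)\bmod F\Big\}.
\]
Suppose that $F^1$ satisfies (i). Then it contains $b(F\oplus0)=F\oplus0$, and its projection to $M_R^r$ lies in $F^r$. The map $F^1/(F\oplus0)\to F^r$ is an isomorphism, since it is so over $k$. Hence
\[
F^1=\Big\{(m;\xi_1,\ldots,\xi_r)\,:\,\xi_i\in F,\ m\equiv\sum_iY_i(\xi_i)\bmod F\Big\},
\]
for unique maps $Y_i:F\to M_R/F$ vanishing modulo $\m_R$. Conversely, for $F^1$ of this form, both parts of (i) amount to the equations $g_i=p^NY_i$. Therefore $L$ is a quotient of
\[
L':=S[[Y]]/(g-p^NY).
\]

For $\xi\in F^1$ and $\lambda\in\Lambda$, condition (i) gives $p^N\xi\lambda=b(a(\xi)\lambda)\in F^1$. The kernel of $L'\to L$ is thus killed by $p^N$, and $(L')^{\fl}=L^{\fl}$. Writing $f=Cg$ and $g=C'f$ for matrices $C,C'$ over $S$, the substitutions $y\mapsto CY$ and $Y\mapsto C'y$ give maps between $S[[y]]/(f-p^Ny)$ and $L'$ which are mutually inverse modulo $p$-power torsion. This gives the first map of the theorem.

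If $F$ is stable under $\Lambda$, we may take $Y=0$. Then $F^1=F\oplus F^r$ is the sum of $b(F\ten\Lambda)$ and $\ker(F\ten\Lambda\to F)\subset Q_R\subset M^1_R$. Both are $\Lambda$-submodules, so (ii) holds. This gives the second map.
\end{proof}

\begin{corollary}\label{truncate}
If $S/I$ is transverse and $N$ is sufficiently large, then $\Def_{\Lambda/p^N}(H_0[p^N])$ has a versal ring $L$ such that $L^{\fl}$ is equivalent to $(S/I)^{\fl}$, and $S/I$ is a retract of $L$.
\end{corollary}
\begin{proof}
By Lemma \ref{indep}, we may take $f$ to be transverse in Theorem \ref{locmod}. Now apply Lemma \ref{tougeron} with $\lambda=p^N$.
\end{proof}

\section{Orders from bilinear equations}\label{orders}

We now show how to prescribe the ring $S/I$ of Definition \ref{SI}.

\begin{proposition}\label{grass}
Assume that $K\ne W[1/p]$, and take a bilinear system $m:\cO_K^{n+1}\by\cO_K^{n+1}\to\cO_K^c$. Then there exist $q>p$, a finite free $W(\bF_q)$-algebra $\Lambda$, and a connected $p$-divisible group $H_0$ over $k$ with $\Lambda$-action, such that $M$ is free of rank $1$ over $\Lambda\ten_{\Z_p}W$, and $S/I$ is a power series ring over
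\[
\cO_K[[x-v_0,\ x'-v_0,\ w_1,\ldots,w_c]]/(m(x,x')-\fd_Kw).
\]
Moreover, $S/I$ is transverse.
\end{proposition}

The rest of the section is devoted to the proof.

\subsection{The order}

By Krasner's lemma, $\cO_K=W[s]/(E)$ for an Eisenstein polynomial $E$ of degree $e\ge2$ with coefficients in some $W(\bF_q)$. Write $\pi\in\cO_K$ for the image of $s$, so we may take $\fd_K=E'(\pi)$, and set
\[
O:=W(\bF_q)[s]/(E)\subset\cO_K.
\]
Changing $m$ modulo $\pi\fd_K$ only translates the coordinates $w$. After enlarging $q$, we may therefore assume that $m$ has coefficients in $O$, and that $q>p$.

\begin{definition}
Let $V$ and $V'$ be copies of $O^{n+1}$, with bases $v_i$ and $v_i'$, and let $U=O^c$, with basis $u_l$. Define
\[
\Lambda:=\begin{pmatrix}O&V&U\\0&O&V'\\0&0&O\end{pmatrix},\qquad
\phi:=\begin{pmatrix}s&v_0&0\\0&s^{e-1}&v_0'\\0&0&s\end{pmatrix}\in\Lambda,
\]
where the multiplication $V\by V'\to U$ is $m$. Write $\epsilon_1,\epsilon_2,\epsilon_3$ for the diagonal idempotents.
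\end{definition}

In $\Lambda[1/p]$, we have
\[
\phi^{-1}=\begin{pmatrix}s^{-1}&-s^{-e}v_0&s^{-e-1}m(v_0,v_0')\\0&s^{1-e}&-s^{-e}v_0'\\0&0&s^{-1}\end{pmatrix}.
\]
Since $m(v_0,v_0')\in sU$, it follows that $p\phi^{-1}\in\Lambda$.

\subsection{The $p$-divisible group}

The ring $\Lambda\ten_{\Z_p}W$ is the product of the rings $\Lambda\ten_{W(\bF_q),\tau}W$, over all embeddings $\tau:\bF_q\to k$. Let $\Phi$ be the element with component $\phi$ when $\tau$ is the inclusion, and $1$ otherwise. On the right module $M:=\Lambda\ten_{\Z_p}W$, define
\[
\mathbf{V}:=\Phi\circ(1\ten\mathrm{Frob}^{-1}),\qquad\mathbf{F}:=(1\ten\mathrm{Frob})\circ p\Phi^{-1},
\]
with $\Phi$ acting by left multiplication. These commute with the right action of $\Lambda$, and $\mathbf{FV}=\mathbf{VF}=p$, so they define a $p$-divisible group $H_0$ with $\Lambda$-action. Modulo $p$, the operator $\mathbf{F}$ kills all factors but one, and it moves that factor because $q>p$. Thus $\mathbf{F}^2\equiv0 \bmod p$, and $H_0$ is connected.

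The Hodge filtration is $F_0=\mathbf{V}M/pM=\Phi M/pM$, which contains all factors of $M_k$ but one. Writing $\Lambda_R:=\Lambda\ten_{W(\bF_q)}R$, it follows that $S/I$ pro-represents the $R$-flat quotients $X$ of the right module $\Lambda_R$ which lift $\Lambda_k/\phi\Lambda_k$.

\subsection{The local model}

Left multiplication by $\phi$ is triangular with respect to the rows of $\Lambda$, with diagonal entries $s,s^{e-1},s$. Hence $\Lambda_k/\phi\Lambda_k=\Lambda_W/\phi\Lambda_W$ has the following basis over $k$, listed by columns, with $0\le j\le e-2$:
\[
\{\epsilon_1\},\qquad\{v_i,\ s^j\epsilon_2\},\qquad\{u_l,\ s^jv_i',\ \epsilon_3\}.
\]
The same elements form $R$-bases for $X\epsilon_1$, $X\epsilon_2$ and $X\epsilon_3$. There are therefore unique relations in $X$ of the form
\begin{equation}\label{rels}
(s-\rho)\epsilon_1=0,\qquad P(s)\epsilon_2+x=0,\qquad(s-\rho'')\epsilon_3+x'(s)+w=0.
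\end{equation}
Here $\rho,\rho''\in R$, the polynomial $P\in R[s]$ is monic of degree $e-1$, and
\[
x=\sum x_iv_i,\qquad x'(s)=\sum x_i'(s)v_i',\qquad w=\sum w_lu_l,
\]
for $x_i,w_l\in R$ and polynomials $x_i'(s)$ of degree at most $e-2$. Modulo $\m_R$, the data $(\rho,P,\rho'',x,x',w)$ reduce to $(0,s^{e-1},0,v_0,v_0',0)$. Multiplying (\ref{rels}) on the right gives
\begin{equation}\label{rels2}
(s-\rho)v_i=0,\qquad(s-\rho)u_l=0,\qquad P(s)v_i'+m(x,v_i')=0.
\end{equation}

Conversely, take any such data, and represent the coefficients of $m$ by polynomials in $s$. The $R[s]$-module with generators $\epsilon_i,v_i,v_i',u_l$ and relations (\ref{rels}) and (\ref{rels2}) is free over $R$ on the basis above, because the relations are triangular with monic diagonal entries. Right multiplication by the generators is well defined on it. It is therefore a quotient of $\Lambda_R$ of the required form if and only if it is killed by $E(s)$. It suffices to check this on the idempotents, which we take in turn.

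For $\epsilon_1$, the condition is that $E(\rho)=0$. This makes $R$ into an $\cO_K$-algebra, with $\pi\mapsto\rho$.

For $\epsilon_2$, write $E=(s-\rho')P+P_1$, with $\deg P_1\le e-2$. Then
\[
E(s)\epsilon_2=P_1(s)\epsilon_2-(\rho-\rho')x.
\]
Since $x_0$ is a unit, this vanishes if and only if $P_1=0$ and $\rho'=\rho$, that is, $P=E/(s-\rho)$.

For $\epsilon_3$, write $E=(s-\rho'')P_2+E(\rho'')$. Then
\[
E(s)\epsilon_3=E(\rho'')\epsilon_3-P_2(s)(x'(s)+w).
\]
If this vanishes, then $E(\rho'')=0$, and the coefficient of $v_0'$ shows that $P$ divides $P_2x_0'$. Since $x_0'$ is a unit in the local ring $R[s]/(P)$, and $P_2$ is monic of degree $e-1$, we deduce that $P_2=P$ and $\rho''=\rho$. Assuming this, (\ref{rels2}) gives
\[
E(s)\epsilon_3=m(x,x'(\rho))-P(\rho)w=m(x,x'(\rho))-E'(\rho)w,
\]
with the coefficients of $m$ evaluated at $s=\rho$.

Thus $S/I$ is generated over $\cO_K$ by the coordinates of $x$, $x'(\rho)$ and $w$, together with the coefficients of $(x'(s)-x'(\rho))/(s-\rho)$, subject only to the equation $m(x,x'(\rho))=\fd_Kw$. As a $W$-algebra it is defined by this and $E(\rho)=0$, and the Jacobian determinant with respect to $(\rho,w)$ is $\pm E'(\rho)^{c+1}$. This is invertible in $(S/I)[1/p]$, so $S/I$ is transverse, completing the proof of Proposition \ref{grass}. \qed

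\section{Singularities of the moduli stack}\label{results}

\subsection{Mixed characteristic}

Given a singularity $R$ over $\cO_{K_0}$ and a finite extension $K$ of $K_0$, write $R_K:=R\ten_{\cO_{K_0}}\cO_K$.

\begin{lemma}\label{combine}
For a transverse bilinear system $m$ over $\cO_{K_0}$, there is an integer $h$ with the following property. Whenever $K\supset K_0$ and $p^h\mid\fd_K$, there is a finite group scheme $G_0$ over $k$, with a versal ring $R_{G_0}$, such that $R_{G_0}^{\fl}$ is equivalent to $(Z_m^{\fl})_K$, and $(Z_m)_K$ is a retract of $R_{G_0}$.
\end{lemma}
\begin{proof}
Take $\delta$ as in (\ref{delta}) for the sequence $m(x,x')$, and $h\ge1$ with $\delta^2\mid p^h$. Apply Proposition \ref{grass} to $m$ over $\cO_K$. Lemma \ref{tougeron} with $\lambda=\fd_K$ shows that $S/I$ is a power series ring over $(Z_m)_K$. For large $N$, Corollary \ref{truncate} then gives the required properties for a versal ring of $\Def_{\Lambda/p^N}(H_0[p^N])$. By Proposition \ref{modtogp}, we may take $G_0:=G(H_0[p^N])$.
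\end{proof}

\begin{theorem}\label{main}
Let $R$ be a flat, stably parallelisable singularity over $\cO_{K_0}$. Then there is an integer $h$ such that $R_K$ occurs on $\cM^{\fl}$ for every finite extension $K$ of $K_0$ with $p^h\mid\fd_K$. In particular, this holds for $K=K_0(\zeta_{p^j})$ whenever $j>h$.

Consequently, for any singularity $R$ over $\cO_{K_0}$, the following are equivalent:
\begin{enumerate}
\item $R_K$ occurs on $\cM^{\fl}$ for some $K$;
\item $R$ is flat, and $R_K$ is stably parallelisable for some $K$.
\end{enumerate}
\end{theorem}
\begin{proof}
The first statement combines Proposition \ref{present} with Lemma \ref{combine}, and the different of $W[\zeta_{p^j}]$ is divisible by $p^{j-1}$. Applying this to $R_K$ shows that (2) implies (1), and the converse is Proposition \ref{necessary}.
\end{proof}

If we allow retractions, then smoothness is the only constraint.

\begin{corollary}
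Let $R$ be a flat singularity over $\cO_{K_0}$ with smooth generic fibre. Then for some $K$, the ring $R_K$ is a retract of a singularity occurring on $\cM^{\fl}$.
\end{corollary}
\begin{proof}
Write $R$ as a completion of a flat algebra $A=\cO_{K_0}[t]/I$ with $A[1/p]$ smooth. Following \cite{Elk}, set $A':=\mathrm{Symm}_A(I/I^2)$. The cotangent module of $A'[1/p]$ is the pullback of $(\Omega_{A}\oplus I/I^2)[1/p]$, so is free. If $R'$ is the completion of $A'$ at the corresponding point of the zero section, then $R$ is a retract of $(R')^{\fl}$, to which Theorem \ref{main} applies.
\end{proof}

\begin{theorem}\label{nilp}
Let $R$ be a singularity over $\cO_{K_0}$ in which $p$ is nilpotent. Whenever $\fd_K$ is sufficiently divisible by $p$, the ring $R_K$ is a retract of a versal ring of some finite group scheme $G_0$ over $k$. In particular, $G_0$ lifts to a ring $C\in\C$ if and only if there is a morphism $R_K\to C$ in $\hat{\C}$.
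\end{theorem}
\begin{proof}
Since $R[1/p]=0$, any polynomial equations for $R$ are transverse, so we may combine Lemmas \ref{bilinear} and \ref{combine}.
\end{proof}

For instance, taking $R=W/p^n$ gives a group scheme which lifts to characteristic $p^n$, but to no ring $C\in\C$ in which $p^n\ne0$.

\subsection{Characteristic $p$}

When $pR=0$, we need neither an extension nor a retraction. Here we can reduce directly to modules over a finite-dimensional algebra, where the universality is well known (compare \cite{HZ} and \cite{Rei}).

\begin{theorem}\label{charp}
Every singularity $R$ with $pR=0$ occurs on $\cM$, at a group scheme with identity component $\alpha_p^{12}$.
\end{theorem}
\begin{proof}
By Lemma \ref{bilinear}, $R$ is equivalent to $Z_m$ for a bilinear system $m$ over $k$. Choose $q>6(p-1)$ such that $m$ is defined over $\bF_q$. Let $V$ be the dual of $\bF_q^{n+1}$, and let $U$ be the quotient of $V\ten V$ by the span of the components of $m$. Set
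\[
B:=\begin{pmatrix}\bF_q&V&U\\0&\bF_q&V\\0&0&\bF_q\end{pmatrix}.
\]
For a $k$-algebra $C$, a left $B\ten_{\bF_q}C$-module structure on $C^3$ in which the idempotents act as the coordinate projections is just a pair $(x,x')$ with $m(x,x')=0$. Let $X_0=k^3$ be the module given by $(v_0,v_0)$. Then $Z_m$ is a versal ring for deformations of $X_0$ over $k$-algebras.

Let $A_0:=\alpha_p\ten_kX_0$. By Proposition \ref{modtogp}, it suffices to show that any deformation $A$ of the $B$-module scheme $A_0$ over $C\in\C$ has $pC=0$, and is canonically of the form $\alpha_p\ten_CX$ for a deformation $X$ of $X_0$.

The action of $\bF_q^{\by}$ decomposes the Hopf algebra of $A$ into free $C$-modules $P_j$, for $0\le j\le3(p-1)$, where $P_j$ has weight $j$ modulo $q-1$ and lifts the degree $j$ part of $k[z_1,z_2,z_3]/(z_i^p)$. The bound on $q$ ensures that the coproduct maps $P_1$ into $P_1\ten1+1\ten P_1$, so $P_1$ consists of primitive elements. Since $p$ kills $A$, it follows that $pP_1=0$, and hence $pC=0$.

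For $z\in P_1$, the element $z^p\in P_p$ is now primitive. However, the reduced coproduct is injective on $P_p$, since it is so over $k$. Thus $z^p=0$, and comparing ranks gives $A=\alpha_p\ten_CX$, for $X$ the dual of $P_1$. Actions of $B$ on $A$ extending that of $\bF_q$ then correspond to $B\ten_{\bF_q}C$-module structures on $X$, as required.
\end{proof}

\subsection{Examples}

\begin{example}
Theorem \ref{main} applies to every flat complete intersection with smooth generic fibre, by the conormal sequence. It also applies to every reduced finite flat local $W$-algebra, for which $\Omega_R[1/p]=0$.
\end{example}

\begin{example}
Let $Y$ be a projective abelian scheme of relative dimension $g\ge2$ over $W$, and $\theta$ a section of a very ample line bundle $\mathcal{N}$, whose divisor is smooth over $W$. Set $C:=\bigoplus_{j\ge0}\mathrm{H}^0(Y,\mathcal{N}^j)$, and let $R$ be the completion of $C/(\theta-p)$ at the vertex of its special fibre. The generic fibre of $\Spec C/(\theta-p)$ is an open subscheme of an abelian variety, so $R$ is flat and stably parallelisable.

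The ring $C/p$ has depth $2$ at the vertex, because $\mathrm{H}^1(Y_k,\cO)\ne0$. Thus $C/(p,\theta)$ has depth $1$ there, and it is smooth elsewhere. For every $K$, the ring $R_K$ therefore has an isolated singularity, with depth $2$ and dimension $g+1$. Hence $\cM^{\fl}$ has normal points at which the dimension exceeds the depth by an arbitrarily large amount.
\end{example}

\begin{proposition}\label{hurwitz}
Assume that $p$ is odd and $n\ge2$, and let $R$ be the ring of invariants of $x\mapsto-x$ on $\tilde R:=W[[x_1,\ldots,x_n]]/(\sum x_i^2-p)$. Then $R_K$ occurs on $\cM^{\fl}$ for some $K$ if and only if $n\in\{2,4,8\}$.
\end{proposition}
\begin{proof}
The ring $\tilde R[1/p]$ is an \'etale double cover of $R[1/p]$, so its odd part $\mathcal{N}$ is an invertible $R[1/p]$-module. Taking invariants in the conormal sequence gives
\[
\Omega_R[1/p]\oplus R[1/p]\cong\mathcal{N}^{\oplus n}.
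\]
For $n=2,4,8$, multiplication in the complex numbers, quaternions or octonions gives an $n\by n$ matrix $\Xi$ of integral linear forms with $\Xi^t\Xi=(\sum x_i^2)1_n$. This trivialises $\mathcal{N}^{\oplus n}$, so Theorem \ref{main} applies.

Conversely, suppose that $R_K$ is stably parallelisable. We may assume that $\sqrt p\in K$. Let $A$ be the $p$-adic completion of the coordinate ring of the complement of the quadric $\sum y_i^2=0$ in $\bP^{n-1}_{\cO_K}$. The substitution $x_ix_j\mapsto py_iy_j/\sum y_l^2$ defines a map $R_K\to A$, under which $\mathcal{N}$ pulls back to $\cO(1)$. Thus $\nu:=[\cO(1)]-1$ satisfies $n\nu=0$ in $\mathrm{K}_0(A[1/p])$.

The rings $A$ and $A/\pi$ are regular, and projective $A/\pi$-modules lift to $A$, so the pushforward $\mathrm{K}_0(A/\pi)\to\mathrm{K}_0(A)$ is zero. By the localisation sequence, $n\nu=0$ in $\mathrm{K}_0(A)$, and hence in $\mathrm{K}_0(A/\pi)$. By \cite{DI}, the class $\nu$ has order $2^{\lfloor(n-1)/2\rfloor}$ on the complement of a smooth quadric in $\bP_k^{n-1}$. This divides $n$ only for $n=2,4,8$.
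\end{proof}

\subsection{The r\^ole of ramification}

Over $W$ itself there is a further constraint, which comes from Wintenberger's theorem (\cite{Win}) that the Hodge filtration of a $p$-divisible group over $W$ has a functorial splitting. It says that nearby points can be joined by a disc.

\begin{proposition}\label{interpolate}
Assume that $p$ is odd and $n\ge2$, and let $G$ be a finite locally free group scheme over $R:=W[x]/(x^2-p^nx)$ with commutative identity component. Then the pullback of $G$ to $W[t]/(t^2-pt)$ along $x\mapsto p^{n-1}t$ extends to $W[[t]]$.
\end{proposition}
\begin{proof}
Let $\Gamma:=G/G^0$, with augmentation ideal $I_{\Gamma}\subset\Z[\Gamma]$, and take $N$ such that $p^N$ kills $G^0$. Under the standard correspondence between group extensions and module extensions, applied to fppf sheaves, $G$ gives an extension of $I_{\Gamma}$ by $G^0$. Its reduction $A$ modulo $p^N$ is a finite locally free commutative group scheme with $\Gamma$-action, whose \'etale quotient is $I_{\Gamma}/p^N$, and
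\[
G\cong\{(a,\gamma)\in A\rtimes\Gamma\,:\,a\text{ lies over }\gamma-1\}.
\]
It therefore suffices to extend $A$ with its $\Gamma$-action.

By Raynaud's theorem (\cite{BBM} Th\'eor\`eme 3.1.1), $A$ embeds in a $p$-divisible group $H$ over $R$. For $\Lambda=\Z_p[\Gamma]$, it is then the kernel of a $\Lambda$-linear isogeny $H^{\Lambda}\to H^1$. All these data are encoded by endomorphisms of $\mathcal{H}:=H^{\Lambda}\by H^1$, so it suffices to extend the pullback of $\mathcal{H}$ together with all endomorphisms of $\mathcal{H}$.

Let $M$ be the Dieudonn\'e module of $\mathcal{H}_k$. The fibres at $x=0$ and $x=p^n$ have Hodge filtrations $F,F'\subset M$, which agree modulo $p^n$. By \cite{Win}, $F$ has a complement $F^c$ which is stable under all endomorphisms of the fibre at $0$. Then $F'$ is the graph of a map $\xi:F\to p^nF^c$, and $\xi$ commutes with $\End(\mathcal{H})$.

The graph of $t\xi/p$ is thus a direct summand of $M[[t]]$, stable under $\End(\mathcal{H})$, and constant modulo $p$. As $p$ is odd, the divided powers on $(p)$ are topologically nilpotent, so Grothendieck--Messing theory gives a lift of $\mathcal{H}_k\ten_kk[[t]]$ to $W[[t]]$ with an action of $\End(\mathcal{H})$. Over $W[t]/(t^2-pt)$, this agrees with the pullback of $\mathcal{H}$, since both are constant modulo $p$ and have the same Hodge filtrations at $t=0$ and $t=p$.
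\end{proof}

\begin{corollary}\label{needram}
Assume that $p$ is odd, and that every deformation of $G_0$ has commutative identity component. Then for $n\ge2$, the flat, stably parallelisable singularity $R=W[x]/(x^2-p^nx)$ is not a retract of any ring equivalent to $R_{G_0}^{\fl}$.
\end{corollary}
\begin{proof}
Otherwise, after adding variables, we have a formally smooth map $\Spf R_{G_0}\to\Def(G_0)$ and a retraction $R\to R_{G_0}^{\fl}\to R$. By Proposition \ref{interpolate} and formal smoothness, the composition $R_{G_0}\to R\to W[t]/(t^2-pt)$ lifts to $W[[t]]$, and the lift factors through $R_{G_0}^{\fl}$. We thus obtain a root of $x^2=p^nx$ in $W[[t]]$ which takes the value $0$ at $t=0$ and $p^n$ at $t=p$. This is impossible, as $W[[t]]$ is a domain.
\end{proof}

\begin{remark}
By Lemma \ref{comm}, the hypothesis of Corollary \ref{needram} holds for all the group schemes constructed in this paper. It would be interesting to know whether Proposition \ref{interpolate} holds with no condition on $G^0$, and whether the retraction in Theorem \ref{nilp} can be removed.
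\end{remark}

\end{document}
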